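\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sub}{Sub}

\begin{document}
\title{Infinite Burnside groups cannot act faithfully with polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an action of a finitely generated group of exponent $N$ either factors through a finite group or has growth at least $\exp(n^{1/(40N)})$. This solves the bounded Burnside problem for groups of bounded displacement permutations of $\mathbb{Z}^d$, for topological full groups of $\mathbb{Z}^d$-actions, and for groups of interval or polygon exchanges: their subgroups of finite exponent are locally finite. The bound on the exponent is necessary, as the torsion groups of Grigorchuk and of Nekrashevych act with linear growth. The proof combines invariant random subgroups, harmonic cocycles obtained as ultralimits, and the entropy of random walks.
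\end{abstract}

\section{Introduction}

A group has \emph{exponent $N$} if all its elements satisfy $g^N=e$. Burnside asked whether a finitely generated group of finite exponent has to be finite. The answer is yes for complex linear groups, as Burnside himself showed \cite{Bu05}, and more generally for residually finite groups, by Zelmanov's solution of the restricted Burnside problem \cite{Z90,Z91}. In general the answer is no, by Novikov and Adian \cite{NA68}.

Without a bound on the orders, there are infinite finitely generated torsion groups with very concrete descriptions as permutation groups. For a metric space $X$, the \emph{wobbling group} $W(X)$ consists of the permutations $g$ of $X$ with $\sup_x d(x,gx)<\infty$. The group $W(\mathbb{Z})$ contains the topological full group of every minimal homeomorphism of the Cantor set. Cornulier \cite{Co14} asked whether such a full group can have an infinite finitely generated torsion subgroup, and Matte Bon \cite{M15} showed that Grigorchuk's group \cite{G80} is one. Nekrashevych \cite{Ne18} then found many more, among them simple groups of intermediate growth, and also torsion groups generated by piecewise isometries of a polygon. For interval exchange transformations, the corresponding question is recorded in \cite{LM20}. This leads to the bounded version of the problem:

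\medskip
\emph{Can an infinite finitely generated group of finite exponent embed in a topological full group of a $\mathbb{Z}^d$-action, in the group of interval exchanges, or in the wobbling group of a space of uniformly polynomial growth?}
\medskip

To our knowledge this has been open already for $W(\mathbb{Z})$. The restricted Burnside theorem does not decide it, since these groups have many finitely generated subgroups with no finite quotients other than the trivial one. The question matters also because topological full groups of minimal $\mathbb{Z}$-actions are amenable \cite{JM13}. An example inside one of them would be an infinite finitely generated amenable group of finite exponent, and no such group is known, see the discussion in \cite{Ne18}.

What the ambient groups have in common is the slow growth of orbits. Let $\Gamma$ be generated by a finite symmetric set $S$ containing $e$, and let it act on a set $X$. Following Le Boudec and Matte Bon \cite{LM22}, the \emph{growth of the action} is
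\[
\vol(n)=\max_{x\in X}|S^nx|.
\]
We prove:

\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely generated group of exponent $N$ acting on a set $X$. Unless the action factors through a finite group,
\[
\vol(n)\geq\exp\bigl(n^{1/(40N)}\bigr)
\]
for all sufficiently large $n$.
\end{thm}

In the terminology of \cite{LM22}, every infinite finitely generated group of finite exponent has a stretched exponential \emph{Schreier growth gap}. The answer to the question above is therefore no:

\begin{cor}\label{cor:wobbling}
Let $X$ be a metric space whose balls of radius $n$ have at most $\exp(n^{o(1)})$ points, uniformly in the center. Then every subgroup of finite exponent of $W(X)$ is locally finite.
\end{cor}

\begin{cor}\label{cor:full}
Subgroups of finite exponent are locally finite in the topological full group of any action of a virtually nilpotent group on the Cantor set, in the group of interval exchange transformations, and in the group of polygon exchange transformations.
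\end{cor}

Two features of Theorem \ref{thm:main} deserve mention.
\begin{itemize}
\item Nothing is assumed about the size of $\Gamma$ itself. A group acting faithfully with linear growth can be free (see \cite{LM22}). So neither Gromov's theorem \cite{Gr81} nor the non-amenability of free Burnside groups \cite{Ad82} excludes such actions.
\item Nothing is assumed about the Schreier graphs beyond their growth. They need not be recurrent, repetitive or one-dimensional, and they need not satisfy a Poincar\'e inequality.
\end{itemize}

Schreier growth gaps were known for groups with property (T) \cite{JS15}, for branch groups \cite{LM20}, for topological full groups, and for many solvable groups, see \cite{LM22} and its references. The first of these results covers the groups of finite exponent that have property (T). However, Osajda \cite{Os18} showed that there are infinite free Burnside groups without this property.

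The argument also says something about torsion groups of unbounded exponent. Let $w_n$ be a product of $n$ independent uniformly chosen elements of $S$.

\begin{thm}\label{thm:order}
Let $\Gamma$ be a finitely generated group without nontrivial finite quotients which has a nontrivial action of polynomial growth. Then $\Prob(w_n^k=e)\to0$ as $n\to\infty$, for every $k\geq1$.
\end{thm}

Thus in Nekrashevych's simple torsion groups, the order of a random element tends to infinity in probability. We do not know whether the bound in Theorem \ref{thm:main} can be made exponential. In particular we do not decide whether a group of intermediate growth can have finite exponent.

The proof goes as follows. The restricted Burnside theorem reduces the problem to groups without finite quotients. For these, we show that an invariant random subgroup of small entropy fixes no nonzero vector in a unitary representation, apart from the vectors fixed by the whole group. Otherwise an ultralimit would produce a harmonic cocycle whose projection to the Schreier graph spreads in more directions than the entropy allows. Consequently the stabilizer of finitely many independent points of an ergodic action is still ergodic. We deduce that the points $x,w_nx,\dots,w_n^kx$ become independent, which is incompatible with $w_n^k=e$.

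Several ingredients come from earlier work. The construction of harmonic cocycles by rescaling is due to Mok \cite{Mo95}, Korevaar--Schoen \cite{KS97} and Shalom \cite{Sh00}. Their comparison with entropy follows Ozawa's proof of Gromov's theorem \cite{Oz18}, which builds on \cite{EK10}, see also \cite{BDKY15}. Working with an almost invariant subspace at a single scale is in the spirit of Shalom--Tao \cite{ST10}. The idea of breaking a law by an element that fixes all but the last point of a trajectory is Ab\'ert's \cite{Ab05}.

\section{Entropy of invariant random subgroups}

We use three classical theorems. A finitely generated linear group is residually finite (Malcev). A subgroup of $GL_m(\mathbb{C})$ of finite exponent is finite \cite{Bu05}. For given $r$ and $N$ there are only finitely many finite $r$-generated groups of exponent $N$; this is the restricted Burnside theorem, which follows from \cite{Z90,Z91}, \cite{HH56} and the classification of finite simple groups.

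\emph{Except in the final deduction of Theorem \ref{thm:main} and its corollaries, $\Gamma$ denotes a finitely generated group without nontrivial finite quotients.} Such a group is perfect, and its finite-dimensional representations are trivial. Since a nonzero positive compact operator has a nonzero finite-dimensional eigenspace, we get:
\begin{itemize}
\item[$(*)$] if a unitary representation of $\Gamma$ has no nonzero invariant vector, then no nonzero Hilbert--Schmidt operator commutes with it.
\end{itemize}

Let $s_1,s_2,\dots$ be independent and uniform in $S$, and put $w_n=s_n\cdots s_1$. Recall that $e\in S$. We write $H$ for Shannon entropy and $I$ for mutual information. The letters $c$ and $C$ denote positive constants depending only on $\Gamma$, $S$ and $N$. Whenever an exponent $N$ appears we assume $N\geq2$.

Let $\Sub(\Gamma)\subset\{0,1\}^\Gamma$ be the compact space of subgroups. An \emph{invariant random subgroup} is a random element $K$ of $\Sub(\Gamma)$ whose law is invariant under conjugation \cite{AGV14}. For example, the stabilizer of a random point of a measure preserving action is one. For a fixed subgroup $K$, let $H_n(K)$ be the entropy of the random coset $w_nK$. For an invariant random subgroup put $h_n=\E H_n(K)$, as in \cite{Bo14}. Clearly
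\begin{equation}\label{eq:basic}
H_n(K)\leq\log|S^nK/K|,\qquad H_n(K)\leq H_n(K\cap K')\leq H_n(K)+H_n(K').
\end{equation}

The following facts are standard. The mutual informations are computed with $K$ fixed.

\begin{lem}\label{lem:entropy}
For an invariant random subgroup $K$,
\[
h_n-h_{n-1}=\E\,I(s_n;w_nK)=\E\,I(s_1;w_nK).
\]
These increments are nonincreasing. In particular $h_n/n$ is nonincreasing and $n(h_n-h_{n-1})\leq h_n$.
\end{lem}

\begin{proof}
Given $s_n=s$, the coset $w_nK$ has entropy $H_{n-1}(K)$. Given $s_1=s$, it has entropy $H_{n-1}(sKs^{-1})$. Both have expectation $h_{n-1}$, which proves the equalities. Since $s_1\to w_nK\to w_{n+1}K$ is a Markov chain, $I(s_1;w_nK)$ does not increase with $n$. Finally, $h_0=0$.
\end{proof}

We call a sequence $a_n\geq0$ \emph{slow} if one of the following holds:
\begin{itemize}
\item[(A)] $\liminf a_n/\log n<\infty$;
\item[(B)] $\Gamma$ has exponent $N$ and $\liminf a_n/n^{1/(36N)}=0$.
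\end{itemize}
An invariant random subgroup is \emph{slow} if its sequence $h_n$ is. In this case $h_n=o(n)$ and $h_n-h_{n-1}\to0$, by Lemma \ref{lem:entropy}. By (\ref{eq:basic}), the intersection of finitely many independent copies of a slow invariant random subgroup is slow.

\section{Harmonic cocycles and vectors fixed by slow random subgroups}

Let $\sigma$ be a unitary representation of $\Gamma$ on a complex Hilbert space. A \emph{cocycle} is a map $b$ with $b(gh)=b(g)+\sigma(g)b(h)$, that is, an orbit map of an affine isometric action. It is \emph{harmonic} if $\sum_{s\in S}b(s)=0$, and its \emph{energy} is $|S|^{-1}\sum_{s\in S}\|b(s)\|^2$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $vv^*$ for the operator $\langle\cdot,v\rangle v$.

Suppose that $b$ is harmonic of energy $1$. Put
\[
T_0=\frac1{|S|}\sum_{s\in S}b(s)b(s)^*,\qquad
MT=\frac1{|S|}\sum_{s\in S}\sigma(s)T\sigma(s)^{-1},\qquad
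A_n=\frac1n\sum_{k=0}^{n-1}M^k .
\]
Then $M$ is a self-adjoint contraction of the space of Hilbert--Schmidt operators. It preserves the set of positive operators of trace $1$, which contains $T_0$. Let $\lambda_n\in(0,1]$ be the operator norm of $A_nT_0$. The sequence $b(s_1\cdots s_n)=\sum_{k\leq n}\sigma(s_1\cdots s_{k-1})b(s_k)$ is a martingale. So for every unit vector $\zeta$,
\begin{equation}\label{eq:variance}
\E\,|\langle b(s_1\cdots s_n),\zeta\rangle|^2=n\langle (A_nT_0)\zeta,\zeta\rangle\leq n\lambda_n .
\end{equation}

The first assertion of the next proposition is as in \cite{Oz18}. The second relies on a stability statement proved in the appendix.

\begin{prop}\label{prop:spread}
We have $\lambda_n\to0$. If $\Gamma$ has exponent $N$, then $\lambda_n\leq Cn^{-1/(36N)}$.
\end{prop}

\begin{proof}
We may restrict $\sigma$ to the closed span of $b(\Gamma)$. If $\zeta$ is an invariant vector, then $\langle b(\cdot),\zeta\rangle$ is a homomorphism to $\mathbb{C}$. It vanishes, so $\zeta=0$. By $(*)$ and strict convexity, $M$ has no nonzero fixed vector. The mean ergodic theorem gives $\lambda_n\leq\|A_nT_0\|_2\to0$.

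Now let $\Gamma$ have exponent $N$. Fix $n$, and put $\lambda=\lambda_n$ and $T=A_n^2T_0$. The operator $T$ is positive of trace $1$, and $\tr(TT_0)=\|A_nT_0\|_2^2\geq\lambda^2$. As $(1-M)T=\frac1n(1-M^n)A_nT_0$, we have
\[
\frac1{|S|}\sum_{s\in S}\|[\sigma(s),T]\|_2^2=2\langle(1-M)T,T\rangle\leq\frac4n .
\]
At most $4\lambda^{-2}$ eigenvalues of $T$ are $\geq\lambda^2/4$. Hence $[\lambda^2/4,\lambda^2/2]$ contains an open interval of length $\lambda^4/20$ free of eigenvalues. Let $P$ be the spectral projection for the eigenvalues above this interval. Its rank $D$ is at most $4\lambda^{-2}$. Comparing matrix entries in an eigenbasis of $T$ gives
\[
\delta:=\max_{s\in S}\|[\sigma(s),P]\|_2\leq20\lambda^{-4}\max_{s\in S}\|[\sigma(s),T]\|_2\leq C\lambda^{-4}n^{-1/2}.
\]
Moreover $T\leq P+\lambda^2/2$, so
\begin{equation}\label{eq:mass}
\frac1{|S|}\sum_{s\in S}\|Pb(s)\|^2=\tr(PT_0)\geq\lambda^2/2 .
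\end{equation}
In particular $D\geq1$.

Let $c$ be the constant of Proposition \ref{prop:stability}. If $\delta>cD^{-8N}$, then $\lambda^{16N+4}\leq Cn^{-1/2}$, which suffices because $32N+8\leq36N$.

Otherwise that proposition gives, after taking adjoints, $\|P\sigma(s)-P\|\leq C\delta$ for $s\in S$. Hence $\|P\sigma(g)-P\|\leq Cm\delta$ for $g\in S^m$. By the cocycle identity,
\[
\Bigl\|Pb(t_1\cdots t_m)-\sum_{i=1}^mPb(t_i)\Bigr\|\leq Cm^2\delta\qquad(t_i\in S).
\]
In particular $\|Pb(s)+Pb(s^{-1})\|\leq C\delta$. Since $\Gamma$ is perfect, each $s\in S$ is represented by a fixed word whose letters can be matched in mutually inverse pairs. Thus $\|Pb(s)\|\leq C\delta$. Now (\ref{eq:mass}) gives $\lambda^5\leq Cn^{-1/2}$, which again suffices.
\end{proof}

The main result of this section is the following analogue of the Mautner phenomenon.

\begin{prop}\label{prop:mautner}
Let $K$ be a slow invariant random subgroup of $\Gamma$. Let $\pi$ be a unitary representation of $\Gamma$ on a separable Hilbert space, without nonzero invariant vectors. Then almost surely $K$ fixes no nonzero vector.
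\end{prop}

\begin{proof}
Let $P_K$ be the projection onto the $K$-fixed vectors. It is measurable in $K$, being the strong limit of the projections onto the vectors fixed by $K\cap S^r$. By invariance of the law of $K$, the operator $Q=\E P_K$ commutes with $\pi$. If $Q=0$ we are done, by separability. Otherwise we restrict $\pi$ to a nonzero spectral subspace of $Q$, and assume that $Q\geq\varepsilon$ for some $\varepsilon>0$. We derive a contradiction in three steps.

\medskip\noindent
\emph{Step 1: almost invariant vectors.} Let $\sigma$ be the representation $\sigma(g)T=\pi(g)T\pi(g)^{-1}$ on Hilbert--Schmidt operators. By $(*)$ it has no nonzero invariant vector. We claim that it has almost invariant vectors.

By Lemma \ref{lem:entropy}, $I(s_{n+1};w_{n+1}K)\to0$ almost surely along a subsequence. Choose a subgroup $K$ for which this holds and which fixes a unit vector $v$. By Pinsker's inequality, the total variation distance between the laws of $sw_nK$ and $w_nK$ tends to $0$ along the subsequence, for each $s\in S$. The vector $\pi(w_n)v$ depends only on $w_nK$. So the positive operators of trace one
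\[
\rho_n=\E\,(\pi(w_n)v)(\pi(w_n)v)^*
\]
are almost invariant in the trace norm. The Powers--St{\o}rmer inequality \cite{PS70} states that $\|\rho^{1/2}-\rho'^{1/2}\|_2^2\leq\|\rho-\rho'\|_1$ for positive trace class operators. Therefore the unit vectors $\rho_n^{1/2}$ are almost invariant for $\sigma$.

Let $K$ be random again, let $K'$ be an independent copy, and put $L=K\cap K'$. This is a slow invariant random subgroup. Let $\Pi_L$ be the projection onto the $\sigma(L)$-fixed vectors. The map $T\mapsto P_KTP_{K'}$ is an orthogonal projection whose range is fixed by $L$. Hence, for every Hilbert--Schmidt operator $T$,
\begin{equation}\label{eq:fixed}
\E\,\|\Pi_LT\|_2^2\geq\E\,\tr(T^*P_KTP_{K'})=\tr(T^*QTQ)\geq\varepsilon^2\|T\|_2^2 .
\end{equation}

\medskip\noindent
\emph{Step 2: passing to an ultralimit.} By Step 1, zero lies in the spectrum of the positive operator $\Delta=1-|S|^{-1}\sum_s\sigma(s)$, but it is not an eigenvalue. Choose $\xi_j$ in the spectral subspace of $\Delta$ for $(0,1/j]$, scaled so that $\langle\Delta\xi_j,\xi_j\rangle=1/2$. Then $\|\Delta\xi_j\|^2\leq1/(2j)$. The cocycles $b_j(g)=\sigma(g)\xi_j-\xi_j$ have energy $1$, and their averages over $S$ tend to $0$. Fix a non-principal ultrafilter. The sequences $(b_j(g))_j$ are bounded, and they define a harmonic cocycle $b$ of energy $1$ in the ultrapower of $\sigma$.

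Let $V_L$ be the closed span of the vectors $b(ug)-b(g)$ with $u\in L$ and $g\in\Gamma$. We claim that
\begin{equation}\label{eq:lower}
\frac1{|S|}\sum_{s\in S}\E\,\dist(b(s),V_L)^2\geq\varepsilon^2 .
\end{equation}
Let $V_{L,r}$ be the span of those vectors with $u\in L\cap S^r$ and $g\in S^r$. For each $s$, and each of the finitely many values of $L\cap S^r$, write the projection of $b(s)$ to $V_{L,r}$ as a linear combination of these vectors. Let $y_j(s,L)$ be the same combination formed with $b_j$. Since
\[
b_j(ug)-b_j(g)=(\sigma(u)-1)\sigma(g)\xi_j ,
\]
we have $\Pi_Ly_j(s,L)=0$. By (\ref{eq:fixed}),
\[
\frac1{|S|}\sum_{s\in S}\E\,\|b_j(s)-y_j(s,L)\|^2\geq\frac1{|S|}\sum_{s\in S}\E\,\|\Pi_Lb_j(s)\|^2\geq\varepsilon^2 .
\]
The expectation on the left is a finite sum, so it commutes with the ultralimit. This proves (\ref{eq:lower}) with $V_{L,r}$ in place of $V_L$. Letting $r\to\infty$ proves the claim.

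\medskip\noindent
\emph{Step 3: comparison with entropy.} Fix $L$ and a unit vector $\zeta$ orthogonal to $V_L$. The formula $f(gL)=\langle b(g^{-1}),\zeta\rangle$ defines a function on $\Gamma/L$. Let $p$ be the law of $w_nL$, and let $p_s$ be its law given $s_1=s$. The martingale property and (\ref{eq:variance}) give
\[
\sum fp=0,\qquad\sum fp_s=\langle b(s^{-1}),\zeta\rangle,\qquad\sum|f|^2p\leq n\lambda_n .
\]
We have $p_s\leq|S|p$, and $(t-1)^2\leq2|S|(t\log t-t+1)$ for $0\leq t\leq|S|$. By the Cauchy--Schwarz inequality,
\[
|\langle b(s^{-1}),\zeta\rangle|^2\leq n\lambda_n\sum\frac{(p_s-p)^2}{p}\leq2|S|\,n\lambda_n\sum p_s\log\frac{p_s}{p} .
\]
The last sum does not depend on $\zeta$, and its average over $s$ is $I(s_1;w_nL)$. Take the supremum over $\zeta$, then average over $s$ and $L$. By (\ref{eq:lower}) and Lemma \ref{lem:entropy},
\[
\varepsilon^2\leq2|S|\,\lambda_n\,n(h_n-h_{n-1})\qquad\text{for all }n\geq1,
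\]
where $h_n$ is the entropy sequence of $L$.

In case (A), $n(h_n-h_{n-1})$ is bounded along a subsequence, while $\lambda_n\to0$. In case (B), the right hand side is at most $Cn^{-1/(36N)}h_n$, by Proposition \ref{prop:spread} and Lemma \ref{lem:entropy}. In both cases it tends to $0$ along a subsequence, a contradiction.
\end{proof}

\section{Proofs of the main theorems}

Let $\Gamma$ act on a standard probability space $(Z,\nu)$, preserving the measure. Let $x$ be a point with law $\nu$, independent of the random walk. The entropy sequence of its stabilizer $\Gamma_x$ is $h_n=H(w_nx\mid x)$. Fix $k\geq1$ and write
\[
\tau(g,x)=(x,gx,\dots,g^kx).
\]
The trajectory $\tau(w_n,x)$ reads the same random word $k$ times. We first show that it nevertheless retains almost no information about the last few letters. Spreading a small amount of information over many independent blocks, as we do below, is a standard device in communication complexity, see \cite{BJKS04}.

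\begin{lem}\label{lem:perturb}
Assume that $h_n=o(n)$. For every $u\in\Gamma$, the total variation distance between the laws of $\tau(uw_n,x)$ and $\tau(w_n,x)$ tends to $0$.
\end{lem}

\begin{proof}
Choose $r\geq1$ with $u\in S^r$. Let $n\geq r$ and put $x_i=w_n^ix$. For $r\leq j\leq n$ define
\[
B_j=(s_j,\dots,s_{j-r+1}),\qquad\tau_j=(w_jx_0,\dots,w_jx_k)=\tau(w_jw_nw_j^{-1},w_jx).
\]
The word $w_jw_nw_j^{-1}=s_j\cdots s_1s_n\cdots s_{j+1}$ is a cyclic rotation of $w_n$. As $\nu$ is invariant, $w_jx$ has law $\nu$ and is independent of all the letters. Thus $(B_j,\tau_j)$ has the same law as $(B_n,\tau(w_n,x))$. Denote the common value of $I(B_j;\tau_j)$ by $I_n$.

Put $Y=(x_1,\dots,x_{k+1})$. Since $w_jx_i=(s_n\cdots s_{j+1})^{-1}x_{i+1}$, the tuple $\tau_j$ is a function of $Y$ and of $s_{j+1},\dots,s_n$. These letters are independent of $B_j$, so
\[
I_n\leq I(B_j;Y\mid s_{j+1},\dots,s_n).
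\]
Sum this over $j=n,n-r,n-2r,\dots$ and use the chain rule. The point $x_1$ is independent of the letters, and each pair $(x_i,x_{i+1})$ has the law of $(x,w_nx)$. We obtain
\[
\lfloor n/r\rfloor I_n\leq I(s_1,\dots,s_n;Y)\leq H(Y\mid x_1)\leq\sum_{i=1}^kH(x_{i+1}\mid x_i)=kh_n .
\]
Hence $I_n\to0$.

The block $B_n$ is uniform on a fixed finite set. By Pinsker's inequality, conditioning on any of its values changes the law of $\tau(w_n,x)$ by $o(1)$ in total variation. One value has product $u$, and one has product $e$. The corresponding conditional laws are those of $\tau(uw_{n-r},x)$ and $\tau(w_{n-r},x)$.
\end{proof}

Combining this with Proposition \ref{prop:mautner}, we get:

\begin{prop}\label{prop:independent}
Assume that the action on $(Z,\nu)$ is ergodic and that $\Gamma_x$ is slow. For all bounded measurable functions $f_0,\dots,f_k$ on $Z$,
\[
\lim_{n\to\infty}\E\prod_{i=0}^kf_i(w_n^ix)=\prod_{i=0}^k\int f_i\,d\nu .
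\]
\end{prop}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being clear. By linearity and the induction hypothesis, we may assume that $\int f_k\,d\nu=0$ and that all $|f_i|\leq1$. Again write $x_i=w_n^ix$.

For $t=(t_1,\dots,t_{k-1})\in Z^{k-1}$, let $K_t$ be the intersection of the stabilizers of the $t_i$, with $K_t=\Gamma$ if $k=1$. Under $\nu^{k-1}$ this is a slow invariant random subgroup. Apply Proposition \ref{prop:mautner} to the functions of mean zero in $L^2(\nu)$. For almost every $t$, the element of least norm in the closed convex hull of $\{f_k\circ u:u\in K_t\}$ is zero, because it is fixed by $K_t$.

For each finite set $F\subset\Gamma$ containing $e$, choose a convex combination
\[
\phi_F=\sum_{u\in F}m_F(u)\,f_k\circ u
\]
of least $L^2$ norm. Given $\varepsilon>0$, dominated convergence provides $r$ such that, with $F(t)=K_t\cap S^r$,
\[
\int\|\phi_{F(t)}\|_{L^2}\,d\nu^{k-1}(t)<\varepsilon .
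\]
The indicator of $\{t:F(t)=F\}$ is a finite linear combination of products of bounded functions of the individual $t_i$. Also $(x_1,\dots,x_k)$ has the same law as $(x_0,\dots,x_{k-1})$. So the induction hypothesis gives
\begin{equation}\label{eq:small}
\lim_{n\to\infty}\E\,|\phi_{F(x_1,\dots,x_{k-1})}(x_k)|=\int\|\phi_{F(t)}\|_{L^1}\,d\nu^{k-1}(t)<\varepsilon .
\end{equation}

Now fix $F\subset S^r$ and $u\in F$, and put
\[
G_F(t_0,\dots,t_k)=\mathbf 1_{\{F(t_1,\dots,t_{k-1})=F\}}\prod_{i=0}^kf_i(t_i).
\]
We claim that
\[
G_F(\tau(uw_n,x))=G_F(x_0,\dots,x_{k-1},ux_k).
\]
If $u$ fixes $x_1,\dots,x_{k-1}$, the two arguments coincide. Otherwise let $x_i$ be the first of these points moved by $u$. Then $(uw_n)^ix=ux_i$ is also moved by $u$, and both sides vanish.

By Lemma \ref{lem:perturb}, it follows that
\[
\E\,G_F(x_0,\dots,x_k)-\E\,G_F(x_0,\dots,x_{k-1},ux_k)\to0 .
\]
Multiply by $m_F(u)$ and sum over the finitely many pairs $(F,u)$. This gives
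\[
\E\prod_{i=0}^kf_i(x_i)-\E\Bigl[\phi_{F(x_1,\dots,x_{k-1})}(x_k)\prod_{i=0}^{k-1}f_i(x_i)\Bigr]\to0 .
\]
By (\ref{eq:small}), $\limsup|\E\prod_{i}f_i(x_i)|\leq\varepsilon$. Since $\varepsilon$ was arbitrary, the induction is complete.
\end{proof}

Next we pass from actions on sets to measure preserving actions.

\begin{prop}\label{prop:sets}
Suppose that $\Gamma$, still without nontrivial finite quotients, acts nontrivially on a set $X$, and that the sequence $\log\vol(n)$ is slow. Then $\Prob(w_n^k=e)\to0$ for every $k\geq1$.
\end{prop}

\begin{proof}
Finite orbits of $\Gamma$ are fixed points, so there is an infinite orbit $\Gamma o$. Let $Z\subset\Sub(\Gamma)$ be the closure of the set of stabilizers of its points. The number $|S^nK/K|$ depends only on $K\cap S^{2n}$. Therefore
\[
n<|S^nK/K|\leq\vol(n)\qquad\text{for all }K\in Z\text{ and all }n.
\]
Since $\liminf\frac1n\log\vol(n)=0$, there are radii $n_j$ with $|S^{n_j+1}o|/|S^{n_j}o|\to1$. Push the uniform measures on $S^{n_j}o$ to $Z$ by the stabilizer map. Any weak limit is invariant under conjugation. Hence $Z$ carries an ergodic invariant probability measure $\nu$. By (\ref{eq:basic}), $\nu$ is the law of a slow invariant random subgroup $K$, which has infinite index.

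The measure $\nu$ has no atom. Indeed, an atom has a finite orbit, so it is a normal subgroup $K$, and it has full mass by ergodicity. Then $K$ acts trivially on $\ell^2(\Gamma/K)$, where $\Gamma$ has no nonzero invariant vector. This contradicts Proposition \ref{prop:mautner}.

The stabilizer of a point $K\in Z$ is its normalizer, which contains $K$. By (\ref{eq:basic}) it is slow too, so Proposition \ref{prop:independent} applies to $(Z,\nu)$. Partition $Z$ into Borel sets $Z_1,\dots,Z_m$ of measure $1/m$. Then
\[
\Prob(w_n^k=e)\leq\sum_{i=1}^m\Prob(x\in Z_i,\ w_n^kx\in Z_i)\longrightarrow\frac1m ,
\]
and $m$ is arbitrary.
\end{proof}

Theorem \ref{thm:order} is case (A) of this proposition.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Now let $\Gamma$ be any finitely generated group of exponent $N$, with an action that does not factor through a finite group. By the restricted Burnside theorem, the intersection $\Gamma_0$ of all subgroups of finite index has finite index. Thus $\Gamma_0$ is finitely generated, has no nontrivial finite quotient, and acts nontrivially. Choose a finite symmetric generating set of $\Gamma_0$ containing $e$. It lies in some $S^m$, so the growth of the action of $\Gamma_0$ satisfies $\vol_0(\lfloor n/m\rfloor)\leq\vol(n)$.

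Suppose that $\vol(n)<\exp(n^{1/(40N)})$ for infinitely many $n$. Then $\log\vol_0(n)$ satisfies (B). Proposition \ref{prop:sets}, applied to $\Gamma_0$ with $k=N$, says that $\Prob(w_n^N=e)\to0$. But this probability equals $1$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:wobbling} and \ref{cor:full}]
If the elements of a finite set $S\subset W(X)$ move points by at most $m$, then $S^nx$ lies in the ball of radius $mn$ around $x$. Theorem \ref{thm:main} now gives Corollary \ref{cor:wobbling}.

In Corollary \ref{cor:full}, a finite set $S$ of transformations is given piecewise by finitely many elements of a virtually nilpotent group. For interval and polygon exchanges this is the group of translations. (For polygons we discard the orbits of the boundaries of the pieces, a null set.) So there is a finite subset $F$ of a virtually nilpotent group with $S^nx\subset F^nx$ for all $x$. The group generated by $S$ therefore acts faithfully with polynomial growth, and Theorem \ref{thm:main} applies.
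\end{proof}

\begin{rem}
The absence of finite quotients cannot be dropped from Propositions \ref{prop:mautner} and \ref{prop:independent}. In $\Gamma=\mathbb{Z}$ the trivial subgroup is slow and fixes every vector. Moreover, for an irrational rotation the three points $x$, $w_nx$, $w_n^2x$ always form an arithmetic progression. Nor can it be dropped from Theorem \ref{thm:order}, as the infinite dihedral group shows.
\end{rem}

\section*{Appendix: almost invariant subspaces for groups of finite exponent}

We prove the statement used in Proposition \ref{prop:spread}. What matters is that the required precision is polynomial in the dimension.

\begin{prop}\label{prop:stability}
Let $\Gamma=\langle S\rangle$ have exponent $N\geq2$ and no nontrivial finite quotient. There are $c,C>0$ with the following property. Let $\sigma$ be a unitary representation of $\Gamma$, and let $P$ be an orthogonal projection of finite rank $D\geq1$. If
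\[
\delta=\max_{s\in S}\|[\sigma(s),P]\|_2\leq cD^{-8N},
\]
then $\|\sigma(s)P-P\|_2\leq C\delta$ for all $s\in S$.
\end{prop}

As in Burnside's argument for linear groups, we use that traces are sums of roots of unity. From the rounded traces we then build an exact representation, by the usual construction of a linear automaton from a Hankel matrix \cite{CP71}.

\begin{proof}
We first fix the parameters. By the restricted Burnside theorem, there are only finitely many finite groups of exponent $N$ with a generating family indexed by $S$. In each nontrivial one, some relation of $\Gamma$ fails. Let $\ell_0$ bound the lengths of one such relation for each of them. Put
\[
m=2D^2,\qquad\ell=\ell_0+Nm^{2N},\qquad R=2m\ell,\qquad\eta=3N^3R^2\delta^2 .
\]
Then $R\leq CD^{4N+2}$ and $\eta\leq Cc^2D^{4-8N}\leq Cc^2D^{-6N}$. We choose $c$ so small that
\begin{equation}\label{eq:eta}
\eta\,(mD)^{2N}<1 .
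\end{equation}

\medskip\noindent
\emph{Rounding the traces.} Let $g\in S^R$ have word length $|g|$. For $z^N=1$, let $E_z=\frac1N\sum_{j=0}^{N-1}z^{-j}\sigma(g)^j$ be the spectral projection of $\sigma(g)$. Then $\|[E_z,P]\|_2\leq N|g|\delta$. The eigenvalues $\theta_i\in[0,1]$ of $E_zPE_z$ satisfy
\[
\sum_i\theta_i=\tr(PE_z),\qquad\sum_i\theta_i(1-\theta_i)=\|(1-E_z)PE_z\|_2^2\leq(N|g|\delta)^2 .
\]
Each $\theta_i$ is within $2\theta_i(1-\theta_i)$ of $\{0,1\}$. So $\tr(PE_z)$ is within $2(N|g|\delta)^2$ of a unique integer $n_z(g)\geq0$. Put $\chi(g)=\sum_zz\,n_z(g)$. Then
\begin{equation}\label{eq:round}
|\tr(P\sigma(g))-\chi(g)|\leq2N^3|g|^2\delta^2 .
\end{equation}
Since $\eta<1$, we have $\sum_zn_z(g)=D$. Thus $\chi(g)$ is an algebraic integer of the $N$-th cyclotomic field, and all its Galois conjugates have modulus at most $D$. Also $\chi(e)=D$.

\medskip\noindent
\emph{The matrix $(\chi(gh))$, with $g,h\in S^{m\ell}$, has rank less than $m$.} The matrix with entries $\tr(P\sigma(g)P\sigma(h)P)$ has rank at most $D^2$. Furthermore
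\[
|\tr(P\sigma(g)(1-P)\sigma(h)P)|\leq|g|\,|h|\,\delta^2 .
\]
By (\ref{eq:round}), the entries of the two matrices differ by at most $\eta$.

Consider an $m\times m$ submatrix of $(\chi(gh))$. All its singular values are at most $mD$, and at least $D^2$ of them are at most $m\eta$. So its determinant has modulus at most $\eta^{D^2}(mD)^{2D^2}$. Every Galois conjugate of the determinant has modulus at most $(mD)^{2D^2}$. The field has degree at most $N$, so the norm of the determinant has modulus at most $(\eta(mD)^{2N})^{D^2}$. This is less than $1$ by (\ref{eq:eta}). The norm is a rational integer, hence the determinant is zero.

\medskip\noindent
\emph{Construction of matrices satisfying the short relations.} Let $r(a)$ be the rank of $(\chi(gh))_{g,h\in S^a}$. It is nondecreasing in $a$ and less than $m$. So there is $a\geq0$ with $a+\ell\leq m\ell$ and $r(a)=r(a+\ell)$. Write $\mathbb{C}[S^j]$ for the span of $S^j$ in the group algebra, and extend $\chi$ linearly. Put
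\[
J=\{y\in\mathbb{C}[S^{a+\ell}]:\chi(gy)=0\text{ for all }g\in S^{a+\ell}\},\qquad V=\mathbb{C}[S^{a+\ell}]/J .
\]
Then $\dim V<m$. The equality of ranks has two consequences. First, $\mathbb{C}[S^a]$ maps onto $V$. Second, in the definition of $J$ it suffices to test $g\in S^a$.

By the second property, if $h\in S^\ell$, $y\in J$ and $hy\in\mathbb{C}[S^{a+\ell}]$, then $hy\in J$. So for $h\in S^\ell$, the formula $\rho(h)[y]=[hy]$, $y\in\mathbb{C}[S^a]$, defines an endomorphism of $V$. The formula remains valid whenever both $y$ and $hy$ lie in $\mathbb{C}[S^{a+\ell}]$. It follows that $\rho(g)\rho(h)=\rho(gh)$ whenever $g,h,gh\in S^\ell$. Hence the $\rho(s)$, $s\in S$, are invertible and satisfy every relation of $\Gamma$ of length at most $\ell$. Let $G\subset GL(V)$ be the group they generate.

\medskip\noindent
\emph{The group $G$ is trivial.} Let $U_j$ be the span of the vectors $(A^{\otimes N},1)$, $A\in\rho(S)^j$, in $\mathrm{End}(V)^{\otimes N}\oplus\mathbb{C}$. The ambient space has dimension at most $m^{2N}$. The spaces $U_j$ increase, and they are constant as soon as two consecutive ones agree. So for $j=m^{2N}$, the space $U_j$ contains $(A^{\otimes N},1)$ for all $A\in G$. Because $Nj\leq\ell$, the linear map
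\[
(A_1\otimes\dots\otimes A_N,t)\mapsto A_1\cdots A_N-t\cdot\mathrm{id}
\]
vanishes on $U_j$. Therefore $G$ has exponent $N$, and it is finite by Burnside's theorem. It satisfies all relations of $\Gamma$ of length at most $\ell_0$, so it is trivial.

\medskip
Consequently $[s]=\rho(s)[e]=[e]$ in $V$, which gives $\chi(s)=\chi(e)=D$ for every $s\in S$. By (\ref{eq:round}),
\[
\|\sigma(s)P-P\|_2^2=2D-2\operatorname{Re}\tr(P\sigma(s))\leq4N^3\delta^2 .\qedhere
\]
\end{proof}

\end{document}
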